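# Finite-dimensional symplectic cohomology and the universality of the Fermat cubic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two long-standing folk questions ask whether the symplectic cohomology of a Liouville manifold, and the wrapped Floer cohomology of a connected noncompact exact Lagrangian, must be either zero or infinite-dimensional. We answer both negatively in characteristic zero. For all large $d$, one Weinstein structure on $\mathbb R^{2d}$ has rational symplectic cohomology of dimension 16. Another contains a Lagrangian plane with wrapped Floer cohomology $\mathbb Q$. Both examples come from a realization theorem. Every finite cell dg category over $\mathbb Q$ is a partially wrapped Fukaya category of some $\mathbb C^n$, and its Calabi–Yau completions of large dimension are wrapped Fukaya categories of Weinstein subdomains of affine Fermat cubics.

## 1. Introduction

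Wrapped Fukaya categories are defined by localization, and removing a stop or a handle acts on them by a quotient [GPS1]. Oh and Tanaka [OT] proved that these $A_\infty$-constructions have the expected $\infty$-categorical universal properties. Here we ask which categories such quotients can produce geometrically. We apply the answer to two questions recorded as folklore by Ganatra [G2, §1].

**Question 1.** For a noncompact Liouville manifold $X$, must $SH^*(X)$ be zero or infinite-dimensional?

**Question 2.** For a connected noncompact exact Lagrangian $L\subset X$ with Legendrian ends, must $HW^*(L,L)$ be zero or infinite-dimensional?

Positive answers would imply the Weinstein conjecture for $\partial_\infty X$ and Arnol'd's chord conjecture for $\partial_\infty L$.

**Previous results.** The strongest general result is Ganatra's [G2]. The wrapped Fukaya category of a positive-dimensional Weinstein manifold is zero or non-proper, and each such $L$ in it is zero or a non-proper object. The dichotomies fail for non-exact manifolds, by Ritter and Ritter–Smith [R, RS].

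There are also algebraic warnings. Rings of differential operators are Calabi–Yau and have finite-dimensional Hochschild homology. Hu, Shende and Wang [HSW] recently gave algebraic counterexamples to a statement that would imply the chord conjecture for boundaries of Weinstein domains. To our knowledge none of these algebras has been realized by a Liouville manifold, and both questions have remained open over every field.

On the realization side, Calabi–Yau completions were known to occur for particular families, such as Milnor fibres and plumbings [LU, KaL]. Lazarev and Sylvan [LS] realized the inversion of finitely many primes by Weinstein subdomains. Efimov [E] showed algebraically that finite cell categories are quotients of categories with full exceptional collections.

**New results.** All Weinstein manifolds below are of finite type.

**Theorem A.** For every sufficiently large $d$ there is a Weinstein manifold $X$, diffeomorphic to $\mathbb R^{2d}$, with
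$$\sum_i \dim SH^i(X;\mathbb Q)\,t^i=2+4t+2t^2+4t^{d-4}+4t^{d-3}.$$

**Theorem B.** For every sufficiently large $d$ there is a Weinstein manifold diffeomorphic to $\mathbb R^{2d}$ with a Lagrangian cocore $L\cong\mathbb R^d$ such that $HW^*(L,L;\mathbb Q)=\mathbb Q$.

So both questions have negative answers over every field of characteristic zero. In Theorem B the unital map $H^*(L;\mathbb Q)\to HW^*(L,L;\mathbb Q)$ is an isomorphism, exactly as if $\partial_\infty L$ had no Reeb chords.

A dg category is *finite cell* if, up to quasi-equivalence, it has finitely many objects and is built by freely adjoining finitely many morphisms $y$, one at a time, with $dy$ a cycle of the preceding stage. Chekanov–Eliashberg algebras with finitely many chords are of this form. A finite cell category $A$ is smooth. Put
$$A^!=\operatorname{Hom}_{A^e}(A,A^e),\qquad \Phi=A^!\otimes_A-,\qquad \Pi_d(A)=T_A(A^![d-1]).$$
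The tensor category $\Pi_d(A)$ is Keller's $d$-Calabi–Yau completion [Ke]. Let $\operatorname{Tw}A$ be the triangulated subcategory of left $A$-modules generated by the representable ones.

**Theorem C.** Let $A$ be a finite cell dg category over $\mathbb Q$, and let $0\ne N\in\operatorname{Tw}A$. For every sufficiently large $d$ there is a Weinstein subdomain of
$$\{z_1^3+\dots+z_{d+1}^3=1\}\subset\mathbb C^{d+1},$$
with completion $X$ and core $\Lambda$, such that the following hold over $\mathbb Q$.

1. $\operatorname{Perf}\mathcal W(\mathbb C^{d+1},\Lambda)\simeq\operatorname{Perf}A$, where $\Lambda$ is made a stop by radial projection.
2. $\operatorname{Perf}\mathcal W(X)\simeq\operatorname{Perf}\Pi_d(A)$.
3. Some cocore $L\subset X$ has $HW^*(L,L)\cong\bigoplus_{j\ge0}\operatorname{Ext}^*_A\big(N,\Phi^jN[j(d-1)]\big)$.
4. If every object of $A$ has class zero in $K_0(\operatorname{Perf}A)$, then $X$ can be taken diffeomorphic to $\mathbb R^{2d}$.

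These manifolds are $(d-2)$-connected, so there is no ambiguity of grading or background class, and no twisted coefficients are involved.

We make no claim in positive characteristic, and we do not disprove the Weinstein or chord conjecture. We have not tried to minimize $d$.

Section 3 presents $A$-modules as cubical diagrams with vanishing conditions on certain faces. Section 4 identifies those faces with the critical handles of the Fermat cubic. Section 5 shows that stabilization produces $\Pi_d(A)$. Section 6 constructs algebras for which the higher tensor powers of $A^!$ contribute nothing to the relevant invariants.

## 2. Conventions and quoted results

Everything is $\mathbb Q$-linear and derived, and limits are homotopy limits. We write $\mathrm{Mod}$ for the $\infty$-category of complexes, $\mathrm{Mod}_A$ for left modules, and $\mathcal C^c$ for the compact objects of $\mathcal C$. Modules over $T_A(P)$ are pairs $(M,\,P\otimes_AM\to M)$. The functor $\Phi$ depends only on $\mathrm{Mod}_A$.

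**(Q) Quotients.** Let $\mathcal D$ be the module category of a smooth dg category. Let $\mathcal C\subset\mathcal D$ be the right orthogonal of a set $E$ of compact objects. By the universal property of quotients [D, OT], $\mathcal C$ is the module category of the quotient by $E$. The inclusion $\iota$ has a left adjoint $q$, and:

- $q$ induces a fully faithful functor $\mathcal D^c/\operatorname{thick}(E)\to\mathcal C^c$ with dense image [Ne];
- $K_0(\operatorname{thick}E)\to K_0(\mathcal D^c)\to K_0(\mathcal C^c)$ is exact [T];
- $\Phi_{\mathcal C}\simeq q\,\Phi_{\mathcal D}\,\iota$ [Ke, Prop. 3.10].

We also use Thomason's theorem that a dense triangulated subcategory consists of all objects whose class lies in the subgroup of $K_0$ that it generates [T].

**(S) Microsheaves** [GPS2, Thm. 1.4]. Let $X$ be a real analytic Weinstein manifold, possibly with a stop, whose relative core $\mathfrak c$ is subanalytic isotropic. Choose an analytic Liouville hypersurface embedding of a defining domain of $X\times\mathbb C^k$ into a cosphere bundle. Define $\mu sh_{\mathfrak c}$ using microsheaves supported on $\mathfrak c\times\mathbb R^k$. Then
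$$\operatorname{Perf}\mathcal W^{op}\simeq\mu sh_{\mathfrak c}(\mathfrak c)^c,$$
and cocores correspond to corepresentatives of microstalks.

**(K) Künneth formula** [KuL, LNS]. For conic subanalytic Lagrangians $\Lambda_1,\Lambda_2$ away from the zero sections, exterior product is an equivalence of sheaves of presentable categories
$$\mu sh_{\Lambda_1}\boxtimes\mu sh_{\Lambda_2}\simeq\mu sh_{\Lambda_1\times\Lambda_2}.$$

**(OC) Open-closed map** [CDGG, Thm. 1.4; G1; GPS1]. For a Weinstein manifold $X^{2d}$ we have $HH_m(\mathcal W(X))\cong SH^{d-m}(X)$.

## 3. Cubical presentations

Let $[1]=\{0<1\}$ and $\mathcal D_n=\operatorname{Fun}([1]^n,\mathrm{Mod})$. Write $\top$ for the top vertex. A word $a\in\{0,1,*\}^n$ names a face of the cube.

Let $\mu_a(M)$ be the total fibre of $M$ on that face. This functor is corepresented by $c_a=c_{a_1}\boxtimes\dots\boxtimes c_{a_n}$, where
$$c_1=(0\to\mathbb Q),\qquad c_0=(\mathbb Q=\mathbb Q),\qquad c_*=(\mathbb Q\to0)$$
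form an exact triangle. Thus
$$K_0(\mathcal D_n^c)=\big(\mathbb Z^3/([c_0]-[c_1]-[c_*])\big)^{\otimes n},\tag{3.1}$$
and the vertices give a basis.

A *presentation* is a pair $(n,E)$, where $E$ is a set of faces. It presents the full subcategory
$$\mathcal C_E=\{M\in\mathcal D_n:\ \mu_a(M)=0\text{ for all }a\in E\}.$$
It is *unimodular* if the classes $[c_a]$, $a\in E$, form a basis of $K_0(\mathcal D_n^c)$.

A functor $\mathcal C_E\to\mathrm{Mod}$ is *cellular* if it is the restriction of $\operatorname{Hom}(c,-)$ for some $c\in\mathcal D_n^c$. By (Q), cellular functors are closed under shifts and under fibres of arbitrary natural transformations.

For a set $U$ of vertices, the *move along $U$* replaces $(n,E)$ by $(n+1,E_U)$, where
$$E_U=\{a1:a\in E\}\ \cup\ \{v*:v\in U\}\ \cup\ \{[0,v]\,0:v\notin U\}.$$
Here $[0,v]$ is the face consisting of the vertices $\le v$. The move along all vertices is called *stabilization* and written $E^+$.

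**Lemma 3.1.** Restriction to last coordinate $1$ is an equivalence $\mathcal C_{E_U}\simeq\mathcal C_E$. It identifies cellular functors, and identifies $\mu_{a1}$ with $\mu_a$. The $2^n$ new faces and the vertices $v1$ together give a basis of $K_0(\mathcal D_{n+1}^c)$. In particular, moves preserve unimodularity.

*Proof.* Write an object of $\mathcal D_{n+1}$ as an arrow $M'\to M$ in $\mathcal D_n$. The conditions say that $M\in\mathcal C_E$, that $M'(v)\simeq M(v)$ for $v\in U$, and that $M'(v)\simeq\operatorname{colim}_{w<v}M'(w)$ for $v\notin U$. By induction on $v$, this says exactly that $M'$ is the left Kan extension of $M|_U$.

This gives the equivalence, and shows that the new vertex functors are finite colimits of old ones. The new face indexed by $v$ has class $\pm[c_{v0}]$ modulo the classes $[c_{w0}]$ with $w<v$ and the classes $[c_{w1}]$. The basis statement follows. ∎

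**Lemma 3.2.** After finitely many moves, any given cellular functor becomes a shift of some $\mu_a$.

*Proof.* Put $P=[1]^n$. The functor has the form $M\mapsto w\otimes_PM$ for some $w:P^{op}\to\operatorname{Perf}\mathbb Q$. Shift $w$ so that all $w(p)$ have homology in degrees $[m,m+b]$, with $m>b+2^n+2$.

We construct a pointed finite simplicial complex $\Sigma$ and a labelling $\ell$ of its simplices by $P$. The base point has label $\top$, each $\Sigma_p=\{\ell\ge p\}$ is a subcomplex, and $\widetilde C_*(\Sigma_\bullet)\simeq w$ as diagrams.

Proceed downwards along a linear extension of $P$. At stage $p$, let $\Sigma_{>p}$ be the union of the base point and the $\Sigma_{p'}$ for $p'>p$. This union is their pointed homotopy colimit, so we have a map
$$\widetilde C_*(\Sigma_{>p})\to w(p).$$
Inductively, $\Sigma_{>p}$ is built up to homotopy from a point and cells of dimensions in $[m,m+b+2^n]$, since each stage raises the dimension bound by at most one. This is the stable range, so its rational Hurewicz map is onto.

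Attach cells along spheres representing a basis of the kernel of the displayed map on homology. Then wedge on spheres for a basis of the cokernel. Do this with simplicial mapping cones, and label the new simplices $p$. Over a field, a complex under a fixed complex is determined by the kernel and cokernel on homology. Hence $\widetilde C_*(\Sigma_p)\simeq w(p)$ under $\widetilde C_*(\Sigma_{>p})$, and the equivalence of diagrams extends over $p$.

Let $J$ be the poset of simplices of $\Sigma$ under reverse inclusion, so that $\ell:J\to P$ is monotone. Checking on corepresentable diagrams gives $\operatorname{colim}_J\ell^*M=C_*(\Sigma_\bullet)\otimes_PM$. Therefore
$$w\otimes_PM\simeq\operatorname{fib}\big(\operatorname{colim}_J\ell^*M\to M(\top)\big).$$

Now stabilize $|J|$ times. This pulls $M$ back to $P\times[1]^J$. Embed $J$ as a full subposet $U$ of this cube by sending $\sigma$ to $\ell(\sigma)$ together with the indicator function of $J_{\le\sigma}$. After the move along $U$, the displayed fibre is $\mu_{\top*}$. ∎

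**Proposition 3.3.** Let $A$ be finite cell and $N\in\operatorname{Tw}A$. There is a presentation with $\mathcal C_E\simeq\mathrm{Mod}_A$ in which $\operatorname{Hom}(N,-)$ is a shift of some $\mu_a$. If all objects of $A$ have class zero in $K_0(\operatorname{Perf}A)$, the presentation can be chosen unimodular.

*Proof.* Given a cellular functor $\psi$ on $\mathcal C_E$, we can perform two operations.

*Killing.* The subcategory $\{\psi=0\}$ has a presentation. Make $\psi$ a face by Lemma 3.2, and add that face to $E$.

*Extending.* The category of triples $(M,\ V\in\mathrm{Mod},\ V\to\psi(M))$ has a presentation. Again make $\psi$ a face. Rotation of exact triangles is an autoequivalence of $\mathcal D_1$ that permutes $\mu_0,\mu_1,\mu_*$ cyclically, up to shift. Rotating in each coordinate, we may assume $\psi(M)=M(\top)$ up to shift. Then
$$\{a1:a\in E\}\cup\{v0:v\text{ a vertex},\ v\ne\top\}$$
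presents the category of triples. Its cellular functors are generated by the old ones and by $V$.

We now construct, by induction on the cells, a presentation of $\mathrm{Mod}_A$ whose cellular functors are those corepresented by $\operatorname{Tw}A$. Extending along $\psi=0$ adjoins an object.

Suppose $A'$ is obtained from $A$ by adjoining $y$ with $dy=z$, where $z:i\to j$ is a cycle of homological degree $r$. An $A'$-module is an $A$-module $M$ with a nullhomotopy of $z:M(i)[r]\to M(j)$. Let $\psi(M)$ be the fibre of this map. A nullhomotopy is the same as a section of $\psi(M)\to M(i)[r]$. Equivalently, it is a complex $V$ with a map $V\to\psi(M)$ whose composite to $M(i)[r]$ is an equivalence.

So $\mathrm{Mod}_{A'}$ is obtained by extending along $\psi$ and then killing $\operatorname{fib}(V\to M(i)[r])$. The cellular functors are still generated by the evaluations at objects. This completes the induction and gives a presentation $(n,E)$.

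Now assume the $K_0$ hypothesis. Then $K_0(\mathcal D_n^c)\to K_0(\mathcal C_E^c)$ is zero. By (Q), there are objects $b_1,\dots,b_{2^n}$ of $\operatorname{thick}(c_a:a\in E)$ whose classes form a basis of $K_0(\mathcal D_n^c)$. Replace $b_1$ by
$$b_1\oplus\bigoplus_{a\in E}(c_a\oplus c_a[1]).$$
The classes are unchanged, and the right orthogonal of the $b_i$ is now exactly $\mathcal C_E$.

Start again from $(n,\varnothing)$. Perform moves until each $\operatorname{Hom}(b_i,-)$ is a face $a_i$, up to shift, reaching $(n',E_0)$. By Lemma 3.1,
$$0\to\mathbb Z^{E_0}\to K_0(\mathcal D_{n'}^c)\xrightarrow{q}K_0(\mathcal D_n^c)\to0$$
is exact, and $q[c_{a_i}]=\pm[b_i]$. Thus $E_0\cup\{a_i\}$ is a unimodular presentation of $\mathrm{Mod}_A$ with the same cellular functors.

In either case, finish by applying Lemma 3.2 to $\operatorname{Hom}(N,-)$. ∎

## 4. The Fermat cubic

### 4.1. Handles and subdomains

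Give $\mathbb C^n$, $n\ge2$, its radial Liouville form $\lambda$. Put
$$f=\sum z_j^3,\qquad F_n=f^{-1}(1),\qquad \rho=|z|^2.$$
The Liouville field of $\lambda|_{F_n}$ is the gradient of $\rho/4$ for the induced metric. It is complete because it grows at most linearly.

Let $\mathsf T=\{z\in\mathbb C:z^3\ge0\}$ be the tripod, and label its three rays $0,1,*$. The set $\Lambda_n=F_n\cap\mathsf T^n$ is Pham's join of $n$ three-point sets, with barycentric coordinates $z_j^3$. Its top simplices, like the open orthants of $\mathsf T^n$, are indexed by $\{0,1,*\}^n$.

**Lemma 4.1.** The function $\rho|_{F_n}$ is Morse. Its critical points are the barycentres of the simplices of $\Lambda_n$, and their stable manifolds are the open simplices.

*Proof.* At a critical point, $\bar z_j=\kappa z_j^2$ for some $\kappa\in\mathbb C$. Multiplying by $z_j$ and summing gives $\kappa=\rho>0$. So the nonzero $z_j^3$ are positive and equal, and the point is a barycentre.

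Suppose it has $m$ nonzero coordinates. The vanishing coordinates affect the constraint only to third order, so each contributes $|z_j|^2$ to the quadratic part of $\rho$. For the others write $z_j^3=(1+u_j+iv_j)/m$, with $\sum u_j=\sum v_j=0$. Since
$$|1+u+iv|^{2/3}=1+\tfrac23u-\tfrac19u^2+\tfrac13v^2+\cdots,$$
the critical point is nondegenerate of index $m-1$, and is a nondegenerate maximum on its simplex.

Consider a locus on which each $z_j$ is required either to vanish or to lie on the real line through a prescribed cube root of unity. It is the fixed set of a group of isometries preserving $\rho$. Hence these loci, and therefore the open simplices, are invariant under the flow. By dimension, each open simplex contains the stable manifold of its barycentre. Every trajectory in the compact set $\Lambda_n$ converges to a critical point, so this containment is an equality. ∎

Fix $E\subset\{0,1,*\}^n$. The top barycentres all have the largest critical value, $n^{1/3}$. Using small bump functions that are constant near these points, raise the critical values indexed by $E$ and lower the other top values. The Liouville field is still gradient-like for the resulting function $\rho'$.

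Let $X_E$ be the completion of the Weinstein domain $\{\rho'\le n^{1/3}\}$. It is an open subset of $F_n$ with the same Liouville form, hence real analytic. Its core $\Lambda_E$ is the semialgebraic set obtained from $\Lambda_n$ by deleting the open simplices in $E$.

**Lemma 4.2.** Let $d=n-1\ge3$. Then $X_E$ is $(d-2)$-connected. If $E$ is unimodular, then $X_E$ is diffeomorphic to $\mathbb R^{2d}$.

*Proof.* The join $\Lambda_n$ is $(d-1)$-connected, and $\Lambda_E$ contains its $(d-1)$-skeleton. This proves the first claim.

We have $H^d(\Lambda_n;\mathbb Z)=(\mathbb Z^3/(1,1,1))^{\otimes n}$. By (3.1) this is $K_0(\mathcal D_n^c)$, with the cochain dual to the simplex $a$ corresponding to $\pm[c_a]$. So unimodularity says that
$$\mathbb Z^E=H^d(\Lambda_n,\Lambda_E;\mathbb Z)\to H^d(\Lambda_n;\mathbb Z)$$
is an isomorphism. Then $\Lambda_E$ is acyclic and simply connected, hence contractible.

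The boundary of the domain is simply connected, since the domain is obtained from a collar of its boundary by handles of index at least $d\ge3$. The $h$-cobordism theorem shows that the domain is a ball. ∎

### 4.2. Microsheaves

On $T^*\mathbb R^2$, with Liouville form $\xi\,dq+\tau\,ds$, consider the region $\tau>0$. Put
$$p=\xi/\tau,\qquad z=\sqrt\tau\,(q-ip),\qquad t=s+pq/2.$$
In these analytic coordinates the Liouville form is $\lambda+\tau\,dt$.

The conic Lagrangian $\widehat{\mathsf T}=\{z\in\mathsf T,\ t=0\}$ is the union of the upward conormals of two $C^1$ graphs $s=g_\pm(q)$. Here $g_\pm=\pm\frac{\sqrt3}2q^2$ for $q\le0$, and $g_\pm=0$ for $q\ge0$.

This is the trivalent front, whose microsheaves are standard (compare [Na]). Sheaves microsupported in $\widehat{\mathsf T}$ and the zero section are diagrams $V_{\rm upper}\to V_{\rm middle}\to V_{\rm lower}$ of stalks on the three regions. The stalk of $\mu sh$ at the vertex is the quotient by constant sheaves, which is $\mathcal D_1$. The microstalks on the rays are the cones of the two arrows and of their composite. Up to shift these are $\mu_0,\mu_1,\mu_*$, and we choose the labels of the rays accordingly.

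Now take $n$-fold products in $T^*\mathbb R^{2n}$. By (K), the sheaf of microsheaves on $\widehat{\mathsf T}^n=\mathsf T^n\times\mathbb R_{>0}^n$ is pulled back from a constructible sheaf $\mathcal M$ on $\mathsf T^n$. This sheaf is the $n$-th exterior power of the sheaf on $\mathsf T$ with restriction functor
$$r=(\mu_0,\mu_1,\mu_*):\mathcal D_1\to\mathrm{Mod}^3.$$
A section of $\mathcal M$ vanishes if it vanishes on all open orthants, because the vertex functors are jointly conservative on each $\mathcal D_m$.

Let $\mathcal M_E\subset\mathcal M$ consist of the sections that vanish on the orthants in $E$. Then $\mathcal M_E(\mathsf T^n)=\mathcal C_E$. Define
$$\mathcal B_E=\mathcal M_E(\mathsf T^n\setminus0),\qquad \operatorname{res}:\mathcal C_E\to\mathcal B_E.$$

**Proposition 4.3.** We have
$$\operatorname{Perf}\mathcal W(X_E)^{op}\simeq\mathcal B_E^c,\qquad \operatorname{Perf}\mathcal W(\mathbb C^n,\Lambda_E)^{op}\simeq\mathcal C_E^c.$$
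For $a\notin E$, the cocore indexed by $a$ corepresents the microstalk on the orthant $a$, up to shift.

*Proof.* We write down the embeddings required by (S). The region $\{\tau_j>0\}\subset T^*\mathbb R^{2n}$ has Liouville form $\lambda+\sum\tau_jdt_j$. Its hypersurface $\{|f(z)|=1\}$ is identified with an open subset of the cosphere bundle.

Let $\varphi_s$ be the Reeb flow of $\lambda$ on $\{|f|=1\}\subset\mathbb C^n$; it is analytic. For small $u+iv\in\mathbb C^n$ put $h=-\sum v_j-\frac12\sum u_jv_j$. For $w$ in a defining domain of $X_E$, set
$$(w,u+iv)\longmapsto\big(z=\varphi_h(w),\ t_j=v_j,\ \tau_j=1+u_j\big).$$
This is an analytic hypersurface embedding. It pulls the contact form back to
$$\lambda|_{X_E}+dh+\sum(1+u_j)\,dv_j=\lambda|_{X_E}+\tfrac12\sum(u_j\,dv_j-v_j\,du_j).$$
It carries $\Lambda_E\times\{v=0\}$ to $\{z\in\Lambda_E,\ t=0,\ \tau_j=1+u_j\}$. The cone on this set fibres, with contractible fibres, over the complement in $\mathsf T^n\setminus0$ of the orthants in $E$. Its microsheaf category is therefore $\mathcal B_E$, and (S) applies.

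For the stopped manifold $(\mathbb C^n,\Lambda_E)$, use the slice $\{\tau_1=1\}$. Embed by $z=w$, $t_1=h$, and $(t_j,\tau_j)=(v_j,1+u_j)$ for $j\ge2$, with the sums in $h$ taken over $j\ge2$. The same calculation applies. The relative core now includes the cone point, so its microsheaf category is $\mathcal M_E(\mathsf T^n)=\mathcal C_E$. ∎

## 5. Stabilization gives the Calabi–Yau completion

Fix a presentation $(n,E)$ with $n\ge1$ and $\mathcal C_E\simeq\mathrm{Mod}_A$.

**Lemma 5.1.** Naturally in $M,M'\in\mathcal C_E$,
$$\operatorname{fib}\big(\operatorname{Hom}(M,M')\to\operatorname{Hom}(\operatorname{res}M,\operatorname{res}M')\big)\simeq\operatorname{Hom}(\Phi M[n],M').$$

*Proof.* First let $n=1$ and $E=\varnothing$. Write $M=(V_0\to V_1)$, with fibre $W$. If $r^L$ is the left adjoint of $r$, then
$$r^LrM=c_0\otimes V_0\ \oplus\ c_1\otimes V_1\ \oplus\ c_*\otimes W.$$
Evaluating at the two vertices shows that the fibre of the counit $r^LrM\to M$ is functorially $(W\to V_0)$. On the other hand, dualizing the standard bimodule resolution of the path algebra of $[1]$ gives
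$$\Phi M=\operatorname{fib}(c_0\otimes V_0\oplus c_1\otimes V_1\to c_0\otimes V_1)\simeq(W\to V_0).$$
So the cofibre of the counit is $\Phi[1]$.

For general $n$, cover $\mathsf T^n\setminus0$ by the sets $\{z_j\ne0\}$. By descent, the fibre in the statement is the total fibre of the cube of morphism complexes over $\mathsf T^n$ and the intersections of these sets. By adjunction, it is corepresented by the total cofibre of the $n$-th tensor power of the counit, applied to $M$. That total cofibre is $(\Phi_{\mathcal D_1}[1])^{\otimes n}=\Phi_{\mathcal D_n}[n]$.

Finally, $\mathcal C_E\subset\mathcal C_\varnothing$ and $\mathcal B_E\subset\mathcal B_\varnothing$ are full subcategories. So for general $E$ the fibre is corepresented by $q\Phi_{\mathcal D_n}\iota M[n]$, which is $\Phi M[n]$ by (Q). ∎

**Lemma 5.2.** There is an equivalence $\mathcal B_{E^+}\simeq\mathcal C_E\times_{\mathcal B_E}\mathcal C_E$. Under it, restriction from $\mathcal C_{E^+}=\mathcal C_E$ is the diagonal.

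*Proof.* Along a wall where exactly one coordinate vanishes, the microstalks of the three adjacent orthants form an exact triangle. If two vanish, so does the third. An object of $\mathcal B_{E^+}$ therefore vanishes on $a*$ for every face $a$, and on both $a0$ and $a1$ for $a\in E$.

Cover $\mathsf T^{n+1}\setminus0$ by $(\mathsf T^n\setminus0)\times\mathsf T$ and $\mathsf T^n\times(\mathsf T\setminus0)$, and impose these vanishing conditions.

- Over the first set, sections are arrows in $\mathcal B_E$ with zero fibre. They form the category $\mathcal B_E$.
- Over the second set, they form $\mathcal C_E^2$.
- Over the intersection, they form $\mathcal B_E^2$.

Descent gives $\mathcal B_E\times_{\mathcal B_E^2}\mathcal C_E^2$, which is the asserted pullback. ∎

**Proposition 5.3.** Let $E^{(k)}$ be the $k$-fold stabilization, with $k\ge3$, and put $d=n+k-1$. Then
$$\mathcal B_{E^{(k)}}\simeq\mathrm{Mod}_{\Pi_d(A)}.$$
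The microstalk on $a1\cdots1$ is $\mu_a$ of the underlying $A$-module.

*Proof.* Abbreviate $\mathcal C=\mathcal C_E$ and $\mathcal B=\mathcal B_E$. For a space $Z$ put
$$\mathcal P(Z)=\operatorname{Fun}(Z,\mathcal C)\times_{\operatorname{Fun}(Z,\mathcal B)}\mathcal B.$$
Then $\mathcal P(\varnothing)=\mathcal B$ and $\mathcal P(\mathrm{pt})=\mathcal C$, and $\mathcal P$ takes pushouts to pullbacks. Iterating Lemma 5.2 gives $\mathcal B_{E^{(k)}}\simeq\mathcal P(S^{k-1})$. The stated microstalk is $\mu_a$ of the value at a point of the sphere.

By James's theorem, $C_*(\Omega S^{k-1})$ is the free augmented algebra on a generator of degree $k-2$. So a local system on $S^{k-1}$ is an object $M$ with a map $u:M[k-2]\to M$, and constant local systems are given by $u=0$. An object of $\mathcal P(S^{k-1})$ is thus an object $M\in\mathcal C$ with a point of
$$\operatorname{fib}\big(\operatorname{Map}(M[k-2],M)\to\operatorname{Map}(\operatorname{res}M[k-2],\operatorname{res}M)\big).$$
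By Lemma 5.1, this space is $\operatorname{Map}(\Phi M[d-1],M)$.

This identification is one of $\infty$-categories. Indeed, for $H:\mathcal C^{op}\times\mathcal C\to\mathrm{Spaces}$, the category of pairs $(M,h\in H(M,M))$ is the restriction to the diagonal of the bifibration classified by $H$. This construction preserves pullbacks in $H$, and Lemma 5.1 is natural in both variables.

Hence $\mathcal P(S^{k-1})$ is the category of pairs $(M,\ \Phi M[d-1]\to M)$. These are the modules over $T_A(A^![d-1])$. ∎

**Proof of Theorem C.** Choose $(n,E)$ and $a$ by Proposition 3.3, stabilizing once if $n=0$. Since $N\ne0$, we have $a\notin E$. For $d\ge n+3$, take $X=X_{E^{(k)}}$ with $k=d+1-n$.

Part 1 follows from Proposition 4.3 and Lemma 3.1. Part 2 follows from Propositions 4.3 and 5.3; the opposite in Proposition 4.3 exchanges perfect left and right modules.

The cocore indexed by $a1\cdots1$ corresponds to a shift of $\Pi_d(A)\otimes_AN$. By adjunction and compactness of $N$, its endomorphism complex is $\bigoplus_j\operatorname{Hom}_A(N,\Phi^jN[j(d-1)])$. This is part 3.

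Part 4 follows from Lemma 4.2, since stabilization preserves unimodularity. ∎

## 6. Two crossed products

Let $\mathbb K$ be a number field and $R=\mathbb K[x,y]$. Let $G\ne1$ be an iterated semidirect product of $r$ copies of $\mathbb Z$ that is the fundamental group of a closed oriented aspherical $r$-manifold. Suppose $G$ acts on the plane $\operatorname{Spec}R$ by $\mathbb K$-affine maps, freely on geometric points.

We study $A=R\rtimes G$ as an algebra over $\mathbb Q$. Its modules are the $G$-equivariant $R$-modules. Let $\omega=\mathbb K\,\partial_x\wedge\partial_y$ be the determinant character of $G$.

### 6.1. Finiteness

The next lemma is a version of Mather's trick [M].

**Lemma 6.1.** Let $B$ be a homotopy retract of a finite cell dg algebra. Then so is $B[x]$. For every automorphism $\phi$ of $B$, the algebra $B\rtimes_\phi\mathbb Z$ is itself finite cell.

*Proof.* Let $B\xrightarrow iS\xrightarrow pB$ exhibit the retract, with $S$ finite cell. The diagonal bimodule of $S$ has a finite semifree resolution. By extension of scalars, so does the bimodule $S_e$ obtained by twisting the right action by any endomorphism $e$. Hence $T_S(S_e)$ is finite cell. Taking $e=\mathrm{id}$ proves the first assertion.

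Now take $e=i\phi p$, and invert the element $t=1\in S_e$ of $T_S(S_e)$. Inverting a morphism requires finitely many cells [D, §3.7], so the resulting algebra $S'$ is finite cell. By the universal property of localization [OT], $\mathrm{Mod}_{S'}$ is the category of homotopy fixed points of $e^*$ on $\mathrm{Mod}_S$.

Two composites $uv$ and $vu$ have equivalent categories of fixed points. Here $e^*=p^*(i\phi)^*$ and $(i\phi)^*p^*\simeq\phi^*$. So $\mathrm{Mod}_{S'}\simeq\mathrm{Mod}_{B\rtimes\mathbb Z}$, compatibly with the forgetful functors to $\mathrm{Mod}$. Taking endomorphisms of those functors gives $S'\simeq B\rtimes\mathbb Z$. ∎

The dg algebra $\operatorname{End}(\mathbb Q\oplus\mathbb Q[1])\otimes\mathbb K$ is smooth and proper over $\mathbb Q$. It is therefore a retract of a finite cell algebra [TV, §2]. Applying Lemma 6.1 repeatedly shows that
$$A'=\operatorname{End}(\mathbb Q\oplus\mathbb Q[1])\otimes A$$
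is finite cell.

Under the Morita equivalence between $A'$ and $A$, the free module corresponds to a shift of $A\oplus A[1]$, which has class zero. By Thomason's theorem, $\operatorname{Tw}A'$ consists of all perfect $A$-modules of class zero. Applying Theorem C to $A'$ gives:

**Corollary 6.2.** Let $N\neq 0$ be a perfect $A$-module of class zero. For all large $d$, the conclusions of Theorem C hold for $A$ and $N$, with $X$ diffeomorphic to $\mathbb R^{2d}$.

### 6.2. The inverse dualizing bimodule

**Lemma 6.3.** We have $\Phi M\simeq\omega\otimes_{\mathbb K}M[-2-r]$. For $j\ge0$,
$$HH_m\big(A,(A^!)^{\otimes_Aj}\big)\cong\bigoplus_{r-i+q-j(2+r)=m}H^i(G;\Omega_R^q\otimes\omega^j).$$

*Proof.* Hochschild homology and cohomology of $A$ are the homotopy orbits and homotopy fixed points, respectively, of those of $R$, with $G$ acting by conjugation. Since $\mathbb K/\mathbb Q$ is étale, $\Omega_{R/\mathbb Q}=\Omega_{R/\mathbb K}$, and $R^!=R\otimes_{\mathbb K}\omega[-2]$ equivariantly. Poincaré duality for $G$ gives
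$$A^!\simeq(A\otimes_RR^!\otimes_RA)^{hG}\simeq(A\otimes_RR^!\otimes_RA)_{hG}[-r].$$
The action is $a\otimes\theta\otimes b\mapsto ag^{-1}\otimes g\theta\otimes gb$. This is an induced $G$-module, and its coinvariants are $\omega\otimes_{\mathbb K}A[-2]$ with the diagonal left action. This proves the first statement.

For the second, write $A=\bigoplus_gRg$. If $g\ne1$, the graph of $g$ misses the diagonal, so $HH_*(R,Rg)=0$. For $g=1$, use the equivariant Hochschild–Kostant–Rosenberg quasi-isomorphism, followed by $H_{r-i}(G;-)\cong H^i(G;-)$. ∎

We will use the following fact, which holds in characteristic zero and follows by comparing leading terms.

**(†)** Let $\sigma$ be a nonzero translation of $\mathbb K[y]$, and let $c\in\mathbb K$. If $c\ne1$, then $c\sigma-1$ is bijective. The map $\sigma-1$ is surjective, with kernel $\mathbb K$.

### 6.3. Proof of Theorem B

Take $\mathbb K=\mathbb Q$, and let the generator of $G=\mathbb Z$ act by
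$$(x,y)\mapsto(2x,\ y+1).$$
The algebra $A$ is a difference-operator analogue of an algebra of differential operators considered in [HSW].

Let $N=R/(x)=\mathbb Q[y]$. It is perfect over $R$. As an $A$-module it is the cone of an endomorphism of $A\otimes_RN$, so it is perfect and has class zero.

The nonzero groups $\operatorname{Ext}^*_R(N,N)$ are $\mathbb Q[y]$ in degree $0$ and $\mathbb Q[y]\,\partial_x$ in degree $1$. After tensoring with $\omega^j$, the generator of $G$ acts on them by $2^j\sigma$ and $2^{j+1}\sigma$. Since
$$\operatorname{Hom}_A(N,\omega^j\otimes N)=\big(\operatorname{Hom}_R(N,N)\otimes\omega^j\big)^{hG},$$
(†) shows that this complex is $\mathbb Q$ for $j=0$ and zero for all $j\ge1$.

By Lemma 6.3 and Corollary 6.2, the cocore in Theorem C(3) has $HW^*(L,L)=\mathbb Q$. ∎

### 6.4. Proof of Theorem A

This example is modelled on Inoue surfaces, whose canonical bundle is flat but not torsion. Put
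$$\mathbb K=\mathbb Q(\sqrt3),\qquad \mathcal O=\mathbb Z[\sqrt3],\qquad \varepsilon=2+\sqrt3.$$
The Galois conjugate of $\varepsilon$ is $\varepsilon^{-1}$. Let $G=\mathcal O\rtimes\langle\gamma\rangle$ act by
$$a\cdot(x,y)=(x+a,\ y),\qquad \gamma\cdot(x,y)=(\varepsilon x,\ y+1).$$
The action is free. Since $\varepsilon$ has norm $1$, the group $G$ is the fundamental group of an oriented torus bundle over the circle. So $r=3$.

*Step 1: cohomology of $\mathcal O$.* Apply (†) to one generator of $\mathcal O\cong\mathbb Z^2$. This gives $H^*(\mathcal O;\mathbb K[x])\cong H^*(\mathbb Z;\mathbb K)$, which is one-dimensional in degrees $0$ and $1$.

Degree $0$ is spanned by $1$. A homomorphism $\mathcal O\to\mathbb K\subset\mathbb K[x]$ can be the coboundary only of a polynomial of degree at most one, and is then a multiple of $a\mapsto a$. So degree $1$ is spanned by Galois conjugation, $\eta:a\mapsto\bar a$.

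The element $\gamma$ acts on functions by inverse pullback, and on $\eta$ by $(\gamma\eta)(a)=\eta(\varepsilon^{-1}a)$. Its eigenvalues are:

| class | $1$ | $\eta$ | $dx$ | $dy$ | $\omega$ |
|---|---|---|---|---|---|
| eigenvalue | $1$ | $\varepsilon$ | $\varepsilon^{-1}$ | $1$ | $\varepsilon$ |

*Step 2: cohomology of $G$.* By Step 1, $H^*(\mathcal O;\Omega_R^*\otimes\omega^j)$ is the direct sum of the eight modules
$$\mathbb K[y]\cdot\eta^\alpha\,dx^\beta\,dy^\delta\,\omega^j,\qquad \alpha,\beta,\delta\in\{0,1\}.$$
On such a summand $\gamma$ acts by $\varepsilon^{\alpha-\beta+j}\sigma$. By (†) and the Hochschild–Serre sequence, the summand contributes one copy of $\mathbb K$ to $H^\alpha(G;-)$ if $\alpha-\beta+j=0$, and nothing otherwise. The surviving classes are:

- for $j=0$: $\ 1,\ dy,\ \eta\,dx,\ \eta\,dx\,dy$;
- for $j=1$: $\ dx\,\omega,\ dx\,dy\,\omega$;
- for $j\ge2$: none.

Put $P=A^![d-1]$. In homological grading, Lemma 6.3 now gives
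$$HH_*(A)=\mathbb K^2[3]\oplus\mathbb K^2[4],\qquad HH_*(A,P)=\mathbb K[d-2]\oplus\mathbb K[d-1],$$
and $HH_*(A,P^{\otimes_Aj})=0$ for all $j\ge2$.

*Step 3: Hochschild homology of $\Pi=T_A(P)$.* Take $P$ cofibrant. There is an exact triangle of bimodules
$$\Pi\otimes_AP\otimes_A\Pi\to\Pi\otimes_A\Pi\to\Pi,$$
whose first map is $a\otimes m\otimes b\mapsto am\otimes b-a\otimes mb$. Tensor it with $\Pi$ over $\Pi^e$, and decompose by tensor weight.

Weight zero contributes $HH_*(A)$. Weight $j\ge1$ contributes the cone of $1-\operatorname{rot}$ on the Hochschild complex of $A$ with coefficients in $P^{\otimes_Aj}$, where $\operatorname{rot}$ cyclically permutes the factors. For $j\ge2$ this cone is acyclic by Step 2. For $j=1$ the rotation is the identity. Therefore
$$HH_*(\Pi)=\mathbb K^2[3]\oplus\mathbb K^2[4]\oplus\mathbb K[d-2]\oplus\mathbb K^2[d-1]\oplus\mathbb K[d].$$

*Step 4: conclusion.* Apply Corollary 6.2, with $N=A\oplus A[1]$. For all large $d$ it gives a Weinstein manifold $X$, diffeomorphic to $\mathbb R^{2d}$, with $\operatorname{Perf}\mathcal W(X)\simeq\operatorname{Perf}\Pi$. By Morita invariance and (OC),
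$$SH^0\cong\mathbb K,\quad SH^1\cong\mathbb K^2,\quad SH^2\cong\mathbb K,\quad SH^{d-4}\cong\mathbb K^2,\quad SH^{d-3}\cong\mathbb K^2,$$
and all other groups vanish. Since $\dim_{\mathbb Q}\mathbb K=2$, this is Theorem A. ∎

## References

- [CDGG] B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini, R. Golovko, *Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors*, arXiv:1712.09126.
- [D] V. Drinfeld, *DG quotients of DG categories*, J. Algebra 272 (2004).
- [E] A. Efimov, *Wall finiteness obstruction for DG categories*, preprint (2023).
- [G1] S. Ganatra, *Symplectic cohomology and duality for the wrapped Fukaya category*, arXiv:1304.7312.
- [G2] S. Ganatra, *Categorical non-properness in wrapped Floer theory*, arXiv:2104.06516.
- [GPS1] S. Ganatra, J. Pardon, V. Shende, *Sectorial descent for wrapped Fukaya categories*, J. Amer. Math. Soc. 37 (2024).
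- [GPS2] S. Ganatra, J. Pardon, V. Shende, *Microlocal Morse theory of wrapped Fukaya categories*, Ann. of Math. 199 (2024).
- [HSW] M. Hu, V. Shende, D. Wang, *A proper dg algebra which does not cogenerate*, arXiv:2609.34193.
- [KaL] D. Karabas, S. Lee, *The wrapped Fukaya category of plumbings*, arXiv:2405.10783.
- [Ke] B. Keller, *Deformed Calabi–Yau completions*, J. Reine Angew. Math. 654 (2011).
- [KuL] C. Kuo, W. Li, *Duality and kernels in microlocal geometry*, arXiv:2405.15211.
- [LNS] W. Li, D. Nadler, V. Shende, *Microsheaf composition of Lagrangian correspondences*, arXiv:2511.19814.
- [LS] O. Lazarev, Z. Sylvan, *Prime-localized Weinstein subdomains*, Geom. Topol. 27 (2023).
- [LU] Y. Lekili, K. Ueda, *Homological mirror symmetry for Milnor fibers of simple singularities*, arXiv:2004.07374.
- [M] M. Mather, *Counting homotopy types of manifolds*, Topology 4 (1965).
- [Na] D. Nadler, *Arboreal singularities*, Geom. Topol. 21 (2017).
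- [Ne] A. Neeman, *The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel*, Ann. Sci. École Norm. Sup. 25 (1992).
- [OT] Y.-G. Oh, H. L. Tanaka, *∞-categorical universal properties of quotients and localizations of A∞-categories*, arXiv preprint (2020).
- [R] A. Ritter, *Floer theory for negative line bundles via Gromov–Witten invariants*, Adv. Math. 262 (2014).
- [RS] A. Ritter, I. Smith, *The monotone wrapped Fukaya category and the open-closed string map*, Selecta Math. 23 (2017).
- [T] R. W. Thomason, *The classification of triangulated subcategories*, Compositio Math. 105 (1997).
- [TV] B. Toën, M. Vaquié, *Moduli of objects in dg-categories*, Ann. Sci. École Norm. Sup. 40 (2007).
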